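\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{Proposition}{Proposition}[subsection]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Lemma}[Proposition]{Lemma}

\newcommand{\bP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fX}{{\mathfrak X}}
\newcommand{\fD}{{\mathfrak D}}
\newcommand{\fW}{{\mathfrak W}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title{Semi-stable alterations of affinoid varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an integral affinoid variety over a $p$-adic field, with arbitrary singularities. We prove that, after a finite extension of the ground field, $X$ has a projective alteration with a strictly semi-stable formal model. A given analytic subset can be turned into a normal crossings divisor at the same time. The same holds for every rigid variety which is projective over an affinoid one, and there are versions in positive characteristic and for non-discrete valuations. This extends de Jong's theorem to spaces which are not algebraizable, even locally.
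\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $K$ be a field which is complete for a non-trivial non-archimedean absolute value, and let $O$ be its valuation ring. If $K$ has characteristic $p>0$, we assume throughout that $[K:K^p]<\infty$. This includes all non-archimedean local fields and all perfect fields.

For a discrete valuation, de Jong \cite{dJ1} proved that an algebraic variety over $K$ acquires strictly semi-stable reduction after an alteration and a finite extension of $K$. In many cohomological questions this theorem takes the place of resolution of singularities. It is natural to ask for the same statement for rigid analytic varieties. When the residue characteristic is positive, this has to our knowledge been open already for affinoid varieties, and even for the pair formed by a polydisc and a hypersurface in it.

Several partial answers are available. A smooth affinoid variety is algebraizable by Elkik \cite{El}, so that de Jong's theorem applies to it; Berkovich's work \cite{Be} rests on this. For smooth quasi-compact spaces, Hartl \cite{Ha} and Temkin \cite{Te2} construct \'etale coverings with strictly semi-stable models, and Zavyalov \cite{Za} gives an equivariant refinement. Singular spaces can be covered by regular ones using Gabber's local uniformization theorem \cite[Exp.~VII]{ILO}. These coverings are not proper. Proper desingularizations exist for quasi-excellent schemes of characteristic zero \cite{Te1} and for those of dimension at most three \cite{CP}. Over a $p$-adic field, the first result applies only to the generic fibre, and the second reaches integral models only for curves and surfaces. Finally, one cannot simply reduce to the algebraic case, because analytic singularities need not be algebraic, cf.\ Section 4.1.

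A rigid variety is said to be {\it projective over an affinoid} if it is a closed analytic subspace of $\bP^r_K\times \Sp A$ for some affinoid algebra $A$. An {\it alteration} of reduced rigid varieties is a proper surjection which is finite outside a nowhere dense analytic subset with nowhere dense preimage. Suppose that $O$ is a discrete valuation ring with uniformizer $\pi$. A formal $O$-scheme $\fX$ and a closed formal subscheme $\fD$ form a {\it strictly semi-stable formal pair} if $\fX$ is Zariski locally \'etale over some
$$\Spf O\langle t_1,\ldots,t_a,s_1,\ldots,s_b,z_1,\ldots,z_c\rangle/(t_1\cdots t_a-\pi),$$
with $\fD$ given by $s_1\cdots s_b=0$. Our main result reads as follows.

\medskip
\noindent{\bf Theorem 1:} {\it Let $K$ be discretely valued. Let $X$ be a reduced and irreducible rigid variety which is projective over an affinoid, $Z\subsetneq X$ an analytic subset and $\fX$ a formal model of $X$. Then there are a finite extension $K'/K$, a strictly semi-stable formal pair $(\fX',\fD')$ over $O_{K'}$ and an $O$-morphism $\fX'\to\fX$ whose generic fibre $\varphi:X'\to X$ is a projective alteration with $\varphi^{-1}(Z)=(\fD')^{rig}$ as sets.}
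\medskip

Since $\fX$ is arbitrary, the theorem also provides semi-stable alterations of all quasi-compact open subspaces of $X$. If one asks only for regularity, the degree can be controlled as in Gabber's refinement of de Jong's theorem.

\medskip
\noindent{\bf Theorem 2:} {\it Let $\Lambda=K\langle T_1,\ldots,T_n\rangle$, or let $K$ be discretely valued and $\Lambda=O\langle T_1,\ldots,T_n\rangle$. Let $Y$ be an integral separated $\Lambda$-scheme of finite type which is flat over $O$, let $Z\subsetneq Y$ be closed, and let $\ell$ be a prime which is invertible in $\Lambda$. Then there is a projective alteration $W\to Y$ of degree prime to $\ell$ such that $W$ is regular and the preimage of $Z$ is a strict normal crossings divisor.}
\medskip

For fields such as ${\mathbb C}_p$ we obtain models which are successive fibrations in nodal curves. We call them nodal towers; the definition is given in Section 2.4.

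\medskip
\noindent{\bf Theorem 3:} {\it Let $K$ be algebraically closed, and let $X,Z,\fX$ be as in Theorem 1. Then there are a nodal tower $\fX'$ and a morphism $\fX'\to\fX$ whose generic fibre is a projective alteration, such that the preimage of $Z$ lies in the boundary of $\fX'$.}
\medskip

The proofs use the fact that an analytic object can be made algebraic in {\it one} variable, by Weierstrass preparation and Elkik's theorem on \'etale coverings. This idea is due to Gabber, who applied it to complete local rings \cite[Exp.~V]{ILO}. Gabber and Zavyalov \cite{GZ} established such a partial algebraization for affinoid algebras in order to prove Artin--Grothendieck vanishing. We apply it to an arbitrary projective alteration of $\Spec O\langle T_1,\ldots,T_n\rangle$. The point is that the blow-up and the finite covering which make up such an alteration can be algebraized together, without any localization. We obtain a relative algebraic curve over $O\langle T_1,\ldots,T_{n-1}\rangle$. De Jong's theorem on curves makes it semi-stable over a projective alteration of the base. This is an object of the same kind in one variable less, so the induction stays within proper morphisms.

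We do not settle the question for all quasi-compact rigid varieties. For simply connected proper spaces without divisors it is the semi-stable reduction problem itself, cf.\ Section 4.3.

Part 1 of the paper contains the algebraization. In Part 2 we carry out the induction for schemes and prove Theorem 2. Theorems 1 and 3 are deduced in Part 3. The examples in Part 4 concern the hypotheses; they show in particular that Theorem 1 fails whenever $[K:K^p]=\infty$.

\medskip
{\it Notation:} We fix $\varpi\in O$ with $0<|\varpi|<1$ and put
$$R_n=O\langle T_1,\ldots,T_n\rangle,\qquad A_n=R_n[1/\varpi].$$
These are normal domains. The ring $A_n$ is regular and excellent \cite{Ki}, and so is $R_n$ if $K$ is discretely valued \cite{Va}. A projective scheme over a ring is a closed subscheme of a projective space over it. An alteration of schemes is a proper, dominant, generically finite morphism of integral schemes. We write $\kappa(Y)$ for the function field of an integral scheme $Y$, and $Y[1/g]$ for the locus where $g$ is invertible. The $\varpi$-adic completion of an $O$-scheme $Y$ is $\widehat Y$. If $Y$ is projective over $R_n$, then $\widehat Y^{rig}$ is the relative analytification of $Y[1/\varpi]$. We abbreviate ``strict normal crossings'' to ``snc''.

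A {\it scheme of type $(m,d)$} is an integral projective $R_m$-scheme which dominates $\Spec R_m$ and whose fibre over the generic point has dimension $d$.

\section{Algebraization in one variable}

In this part $n\geq 1$, and we put $P=R_{n-1}[T_n]\subset R_n$. The valuation need not be discrete.

\subsection{The ring $R_n$ as a completion}

\begin{Lemma}\label{Weierstrass}
(i) Let $0\neq h\in R_n$. After an $O$-automorphism of $R_n$ we have $h=cuf$ with $c\in O\setminus\{0\}$, $u\in R_n^\times$ and $f\in P$ monic in $T_n$.

(ii) Let $\fp\subset R_n$ be a prime ideal with $\varpi\notin\fp$. Then there is a finite injective $O$-homomorphism $R_m\to R_n/\fp$ for some $m\leq n$.
\end{Lemma}

\begin{proof}
(i) Write $h=ch_1$ with $h_1$ of Gauss norm $1$. A substitution $T_i\mapsto T_i+T_n^{\alpha_i}$, $i<n$, makes $h_1$ distinguished in $T_n$. Weierstrass preparation gives $h_1=uf$, where $u\in A_n^\times$ and $f$ is monic of norm $1$ \cite[5.2.2, 5.2.4]{BGR}. Both $u$ and $u^{-1}$ have norm $1$.

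(ii) If $\fp\neq 0$, apply (i) to a non-zero element of $\fp$. Then $f\in\fp$, so $R_n/\fp$ is finite over $R_{n-1}/(\fp\cap R_{n-1})$ by Weierstrass division. We conclude by induction.
\end{proof}

Fix a monic polynomial $f\in P$ and set
$$g=\varpi f.$$
By a {\it neighbourhood of $g$} we mean an \'etale $P$-algebra $B$ which is a domain and satisfies $P/gP\cong B/gB$. We need the following theorem of Elkik \cite[Th\'eor\`eme 5]{El}, in the non-noetherian form proved by Gabber and Ramero \cite[\S 5.4]{GR}.

\begin{Theorem}\label{Elkik}
Let $H$ be a ring which is henselian along a non-zero-divisor $t$, and let $H^\wedge$ be its $t$-adic completion. Then base change is an equivalence between finite \'etale $H[1/t]$-algebras and finite \'etale $H^\wedge[1/t]$-algebras.
\end{Theorem}

\begin{Lemma}\label{neighbourhood}
(i) The ring $R_n$ is the $g$-adic completion of $P$.

(ii) For each neighbourhood $B$ of $g$ there is a unique $P$-homomorphism $B\to R_n$. It is injective, and it is bijective modulo every power of $g$ and modulo every power of $\varpi$.

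(iii) Every finite \'etale $R_n[1/g]$-algebra has the form $E_0\otimes_BR_n$, for a neighbourhood $B$ of $g$ and a finite \'etale $B[1/g]$-algebra $E_0$.
\end{Lemma}

\begin{proof}
(i) The inclusion $P\subset R_n$ is bijective modulo $\varpi^j$ by definition, and modulo $f^j$ by Weierstrass division. For $M=P$ and for $M=R_n$ we have an exact sequence
$$0\to M/f^jM\xrightarrow{\ \varpi^j\ }M/g^jM\to M/\varpi^jM\to 0.$$
Hence $P/g^jP=R_n/g^jR_n$. Since $R_n$ is $\varpi$-adically complete and $g\in\varpi R_n$, it is also $g$-adically complete.

(ii) Let $B$ be any \'etale $P$-algebra with $B/gB=P/gP$. Then $B/g^jB=P/g^jP$ for all $j$, so $R_n$ is the $g$-adic completion of $B$ as well. This gives the homomorphism and its uniqueness. Bijectivity modulo $\varpi^j$ follows because $\varpi^j$ divides $g^j$. The kernel is a prime ideal lying over $(0)\subset P$. If $B$ is a domain, it is therefore zero.

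(iii) The henselization of $P$ along $g$ is the filtered colimit of the \'etale $P$-algebras $B$ with $B/gB=P/gP$. By (i) and Theorem \ref{Elkik}, the given algebra descends to $B[1/g]$ for one of these $B$. As $P$ is a normal domain, $B$ is a finite product of domains. The map $B\to R_n$ factors through one factor $B_1$. So does the isomorphism $B/gB\cong R_n/gR_n$, whence $B_1/gB_1=B/gB$. We replace $B$ by $B_1$.
\end{proof}

The next lemma will transport regularity from $B$ to $R_n$.

\begin{Lemma}\label{regular}
Let $B$ be a neighbourhood of $g$. Let $(B',\Lambda)=(B[1/\varpi],A_n)$, or let $K$ be discretely valued and $(B',\Lambda)=(B,R_n)$. Let $U$ be a regular proper $B'$-scheme with an snc divisor $D$. Then $V=U\otimes_{B'}\Lambda$ is regular, and the pull-back of $D$ is an snc divisor on $V$.
\end{Lemma}

\begin{proof}
Let $\fm\subset\Lambda$ be a maximal ideal and $\fn=\fm\cap B'$. We claim that $B'/\fn^j\cong\Lambda/\fm^j$ for all $j$. If $\Lambda=R_n$, then $\varpi\in\fm$, and the claim follows from Lemma \ref{neighbourhood} (ii). Let $\Lambda=A_n$. The subring $B'$ is dense and $A_n/\fm^2$ is finite-dimensional over $K$, so $B'\to A_n/\fm^2$ is onto. Hence $\fn$ is maximal and the map of completed local rings is surjective. Its target has dimension $n$. Its source is regular of dimension at most $n$, because $B'$ is \'etale over $A_{n-1}[T_n]$. The map is therefore bijective, and the claim follows.

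By properness, a closed point $v\in V$ lies over some maximal ideal of $\Lambda$. The claim gives $\widehat\cO_{U,u}\cong\widehat\cO_{V,v}$, where $u$ is the image of $v$. Thus $\cO_{V,v}$ is regular, and the local equations of the components of $D$ through $u$ are part of a regular system of parameters in it. This suffices, since every point of $V$ specializes to a closed point.
\end{proof}

\subsection{Algebraization of alterations}

Inseparability is removed first. Let ${\rm char}\,K=p>0$, and let $q$ be a power of $p$. Then $K^{1/q}$ is a finite extension of $K$ satisfying our standing assumption, and
$$A_n^{1/q}=K^{1/q}\langle T_1^{1/q},\ldots,T_n^{1/q}\rangle,\qquad R_n^{1/q}=O^{1/q}\langle T_1^{1/q},\ldots,T_n^{1/q}\rangle .$$
The first ring is finite over $A_n$. The second is finite over $R_n$ if $K$ is discretely valued or algebraically closed.

\begin{Lemma}\label{inseparable}
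Let $\Lambda$ be one of the rings $A_n$, $R_n$, and assume that $\Lambda^{1/p}$ is finite over $\Lambda$. Let $Y\to\Spec\Lambda$ be a projective alteration. For large $q$, the scheme $Y'=(Y\otimes_\Lambda\Lambda^{1/q})_{red}$ is a generically \'etale projective alteration of $\Spec\Lambda^{1/q}$, and $Y'\to Y$ is a finite alteration of $p$-power degree.
\end{Lemma}

\begin{proof}
The map $Y'\to Y$ is a finite universal homeomorphism. Let $F$ be the fraction field of $\Lambda$ and let $L$ be its separable closure in $\kappa(Y)$. For large $q$ we have $\kappa(Y)\subset L^{1/q}=LF^{1/q}$. Hence $\kappa(Y')=LF^{1/q}$ is separable over $F^{1/q}$.
\end{proof}

\begin{Proposition}\label{algebraization}
Let $Y$ be of type $(n,0)$ and generically \'etale over $R_n$, and let $Z\subsetneq Y$ be closed. After an $O$-automorphism of $R_n$ there are an element $g=\varpi f$ with $f\in P$ monic, a neighbourhood $B$ of $g$ and an integral projective $B$-scheme $Y_0$ with the following properties.

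(i) The function $g$ vanishes on $Z$.

(ii) The scheme $Y_0[1/g]$ is finite \'etale over $B[1/g]$, and $Y_0[1/g]\otimes_BR_n\cong Y[1/g]$.

(iii) Let $W$ be an integral $R_n$-scheme on which $g\neq0$, and let $W\to Y_0$ be a $B$-morphism. Then the induced morphism $W[1/g]\to Y[1/g]$ extends to an $R_n$-morphism $W\to Y$.
\end{Proposition}

\begin{proof}
Embed $Y$ in $\bP^r_{R_n}$, with coordinates $x_0,\ldots,x_r$ such that $x_0$ does not vanish identically on $Y$. The image of $Z\cup(Y\cap\{x_0=0\})$ is a proper closed subset of $\Spec R_n$. Choose $0\neq h\in \varpi R_n$ vanishing on this image such that $Y[1/h]$ is finite \'etale over $R_n[1/h]$. Write $h=cuf$ as in Lemma \ref{Weierstrass} and put $g=\varpi f$. Then $g$ and $h$ have the same zero set, so (i) holds. Moreover $Y[1/g]=\Spec E$ for a domain $E$ which is finite \'etale over $R_n[1/g]$, and the functions $e_i=x_i/x_0$ lie in $E$.

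Lemma \ref{neighbourhood} (iii) gives $B$ and $E_0$ with $E=E_0\otimes_BR_n$. A non-trivial decomposition of $E_0$ would have factors of positive rank over $B[1/g]$ and would decompose $E$. So the noetherian normal ring $E_0$ is a domain. Multiplying finitely many generators of $E_0$ by a large power of $g$ makes them integral over $B$. In this way we find a finite $B$-subalgebra $C_0\subset E_0$ with $C_0[1/g]=E_0$. Let $C$ be the image of $C_0\otimes_BR_n$ in $E$. It is the quotient of $C_0\otimes_BR_n$ by its $g$-power torsion, and $C[1/g]=E$.

Choose $j$ such that $c_i=g^je_i\in C$ for $i=1,\ldots,r$, and put $c_0=g^j$. The map $C_0\to C/g^jC$ is onto by Lemma \ref{neighbourhood} (ii). So there are $c_i'\in C_0$ with $c_i'\equiv c_i$ modulo $g^jC$. The ideal $I_0=(g^j,c_1',\ldots,c_r')$ of $C_0$ then satisfies
$$I_0C=(c_0,c_1,\ldots,c_r).$$
Let $Y_0$ be the blow-up of $\Spec C_0$ in $I_0$. It is integral and projective over $B$. Since $g^j\in I_0$, we have $Y_0[1/g]=\Spec E_0$, which proves (ii).

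Let $W$ be as in (iii). As $\cO_W$ has no $g$-torsion, the morphism $W\to\Spec(C_0\otimes_BR_n)$ factors through $\Spec C$. The ideal $I_0\cO_W$ is locally principal and contains $g^j$, so it is invertible. It is generated by $c_0,\ldots,c_r$. Hence $(c_0:\cdots:c_r)$ defines an $R_n$-morphism $W\to\bP^r_{R_n}$. On the dense open subset $W[1/g]$ this is the given morphism $(1:e_1:\cdots:e_r)$ to $Y[1/g]$. Since $W$ is reduced and $Y$ is closed, it factors through $Y$.
\end{proof}

The scheme $Y_0$ is quasi-projective over $R_{n-1}$. We denote by $\overline Y_0$ its closure in a projective space over $R_{n-1}$ and put
$$Z_0=\overline Y_0\setminus Y_0[1/g].$$
As $\kappa(Y_0)$ is finite over the fraction field of $P$, {\it the scheme $\overline Y_0$ is of type $(n-1,1)$.} Alterations of $Y_0$ give rise to alterations of $Y$ as follows.

\begin{Corollary}\label{transfer}
Let $U\to Y_0$ be an alteration of degree $e$ with $U$ projective over $B$, and put $V=U\otimes_BR_n$. The fibre of $V$ over the generic point of $\Spec R_n$ is the spectrum of a $\kappa(Y)$-algebra of dimension $e$. If $W\subset V$ is the reduced closure of a point of this fibre, then there is an alteration $W\to Y$ over $R_n$, and $g$ vanishes on the preimage of $Z$. The same holds with $Y_0[1/\varpi]$, $B[1/\varpi]$ and $Y[1/\varpi]$ in place of $Y_0$, $B$ and $Y$.
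\end{Corollary}

\begin{proof}
Since $B\to R_n$ is injective, property (ii) identifies the fibre with the spectrum of $\kappa(U)\otimes_{\kappa(Y_0)}\kappa(Y)$. Property (iii) gives a dominant generically finite morphism $W\to Y$. It is proper, because $W$ is projective over $R_n$. The assertion on $Z$ is (i). The same argument applies after inverting $\varpi$.
\end{proof}

\section{Alterations of schemes over Tate algebras}

We pass from type $(m,d)$ to type $(m,d-1)$ by fibring in curves, and from type $(n,0)$ to type $(n-1,1)$ by Proposition \ref{algebraization}. Both steps lower $2m+d$.

\subsection{Fibrations in curves}

A semi-stable curve is a proper flat morphism of finite presentation whose geometric fibres are connected curves with at most ordinary double points. It is {\it split} if in each fibre the singular points are rational and the irreducible components are smooth and geometrically irreducible. We quote two results of de Jong.

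\begin{Theorem}\label{deJong}
(i) {\rm (\cite[Theorem 2.4]{dJ2} with \cite[Theorem 5.8]{dJ1})} Let $Y\to S$ be a dominant projective morphism of integral excellent schemes with one-dimensional generic fibre, and let $Z\subsetneq Y$ be closed. Then there are a projective alteration $S_1\to S$, a projective split semi-stable curve $\rho:X_1\to S_1$, an alteration $X_1\to Y$ over $S$, disjoint sections $\sigma_1,\ldots,\sigma_k$ of $\rho$ into its smooth locus, and a closed subset $D_1\subsetneq S_1$ with the following property:
\begin{itemize}
\item[$(\ast)$] $\rho$ is smooth over $S_1\setminus D_1$, and the preimage of $Z$ lies in $\rho^{-1}(D_1)\cup\bigcup_i\sigma_i(S_1)$.
\end{itemize}

(ii) {\rm (\cite[Proposition 3.6]{dJ1})} Let $S$ be excellent and regular with an snc divisor $D$. Let $X\to S$ be a split semi-stable curve which is smooth over $S\setminus D$. Then there is a projective modification $X'\to X$, centred in the singular locus of $X$, such that $X'$ is regular and is a split semi-stable curve over $S$.
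\end{Theorem}

In the next lemma $R_m$ need not be noetherian.

\begin{Lemma}\label{fibration}
Let $Y$ be of type $(m,d)$ with $d\geq1$, and let $Z\subsetneq Y$ be closed. Then there are a scheme $S_1$ of type $(m,d-1)$, a projective split semi-stable curve $\rho:X_1\to S_1$ and an alteration $X_1\to Y$ over $R_m$, together with $\sigma_i$ and $D_1$ as above satisfying $(\ast)$.
\end{Lemma}

\begin{proof}
Choose $d-1$ elements of $\kappa(Y)$ which are algebraically independent over $R_m$. They define a dominant rational map from $Y$ to $S=\bP_{R_m}^{d-1}$. Replacing $Y$ by the closure of its graph, we may assume that $Y\subset\bP^r_S$ has one-dimensional generic fibre over $S$. The set $Z$ lies in the zero set of a bihomogeneous polynomial $H$ which does not vanish identically on $Y$.

Choose a finitely generated subring $R^0\subset R_m$ which contains the coefficients of $H$, and put $S^0=\bP^{d-1}_{R^0}$. If $R^0$ is large enough, the generic fibre of $Y\to S$ descends to a curve in $\bP^r_{\kappa(S^0)}$, which is necessarily integral. Let $Y^0$ be its closure in $\bP^r_{S^0}$. Then $Y$ is the closure of the generic fibre of $Y^0\times_{S^0}S\to S$.

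Apply Theorem \ref{deJong} (i) to $Y^0\to S^0$ and the zero set of $H$. We get a curve $X_1^0\to S_1^0$. Let $S_1$ be the reduced closure of a point in the generic fibre of $S_1^0\times_{S^0}S\to S$. It is of type $(m,d-1)$ and dominates $S_1^0$. Pull back the curve, the sections and the closed subset to $S_1$. The resulting scheme $X_1$ is integral, since it is flat over $S_1$ with geometrically integral generic fibre. Hence $X_1\to Y^0\times_{S^0}S$ factors through $Y$. On the generic fibres over $S$ it is a finite morphism of integral curves. So $X_1\to Y$ is an alteration, and $(\ast)$ is inherited from $X_1^0$.
\end{proof}

For the same reason, $X_1\times_{S_1}S_2$ is an alteration of $Y$ for every alteration $S_2\to S_1$.

\subsection{Semi-stable alterations}

In this section $K$ is discretely valued, with residue field $k$. A {\it semi-stable pair} over $O$ consists of a regular noetherian flat $O$-scheme $W$ and an snc divisor $D$ on it such that
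\begin{itemize}
\item[(a)] the special fibre $W_k$ is reduced, of finite type over $k$, and contained in $D$;
\item[(b)] every intersection of components of $D$, at least one of which lies in $W_k$, is smooth over $k$.
\end{itemize}
We do not require $W$ to be of finite type over $O$. The following computation is the one used in \cite[\S 6]{dJ1}.

\begin{Lemma}\label{pairs}
Let $(S,D)$ be a semi-stable pair. Let $\rho:X\to S$ be a split semi-stable curve which is smooth over $S\setminus D$, with disjoint sections $\sigma_i$ into its smooth locus. If $X$ is regular, then $X$ and $E=\rho^{-1}(D)\cup\bigcup_i\sigma_i(S)$ form a semi-stable pair.
\end{Lemma}

\begin{proof}
Condition (a) holds because $\rho$ is flat with reduced fibres. The remaining conditions are clear where $\rho$ is smooth. Let $x$ be a node of a fibre, and let $t_1,\ldots,t_a$ be local equations of the components $D_1,\ldots,D_a$ of $D$ through $\rho(x)$. \'Etale locally at $x$ the curve is given by an equation $uv=h$. Since $h$ vanishes only on $D$, it is a unit times a monomial in the $t_i$. Since $X$ is regular, this monomial has degree one. We may thus assume that the equation is $uv=t_1$.

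Then $u,v,t_2,\ldots,t_a$ are part of a regular system of parameters, and $E$ is defined by their product. The branches $u=0$ and $v=0$ meet in a node of the fibre over the generic point of $D_1$. The components of this fibre are smooth, so the two branches belong to different components of $E$. Hence $E$ is an snc divisor.

Consider an intersection $\Sigma$ of components of $E$ through $x$ as in (b). Let $J\subset\{2,\ldots,a\}$ be the set of indices for which $t_i=0$ is one of its equations, and put $D_J=\bigcap_{i\in J}D_i$. If $u=0$ or $v=0$ occurs among the equations, then $\Sigma$ is smooth at $x$ over $D_J\cap D_1$, and the latter is smooth over $k$. Otherwise both $D_J$ and $D_J\cap D_1$ are smooth over $k$. Then $t_1$ is part of a system of \'etale coordinates on $D_J$, and the hypersurface $uv=t_1$ over $D_J$ is smooth over $k$.
\end{proof}

\begin{Theorem}\label{semistable}
Let $Y$ be of type $(m,d)$ and let $Z\subsetneq Y$ be closed. Then there are a finite extension $K'/K$, a semi-stable pair $(W,D)$ over $O_{K'}$ and an alteration $W\to Y$ over $O$, such that $W$ is projective over $R_m$ and the preimage of $Z$ lies in $D$.
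\end{Theorem}

\begin{proof}
We argue by induction on $2m+d$, for all fields $K$ at once. If $m=d=0$, put $K'=\kappa(Y)$. The ring $O_{K'}$ is finite over $O$, and $W=\Spec O_{K'}$ maps to $Y$ by the valuative criterion. We take for $D$ the closed point.

Let $d\geq1$. Choose $X_1\to S_1$ and $D_1$ as in Lemma \ref{fibration}. The induction hypothesis for $(S_1,D_1)$ gives a semi-stable pair $(S_2,D_2)$ over some $O_{K'}$. Apply Theorem \ref{deJong} (ii) to the curve $X_1\times_{S_1}S_2$, and call the resulting regular scheme $W$. The modification is an isomorphism over the smooth locus of the curve, so the sections lift to $W$. The assertion follows from Lemma \ref{pairs} and $(\ast)$.

Let $d=0$ and $m=n\geq1$. By Lemma \ref{inseparable} we may assume, after replacing $K$ by some $K^{1/q}$, that $Y$ is generically \'etale over $R_n$. Choose $g,B,Y_0$ as in Proposition \ref{algebraization}. The induction hypothesis applies to $(\overline Y_0,Z_0)$ and gives a semi-stable pair $(\overline U,\overline D)$ over some $O_{K'}$. Let $U\subset\overline U$ be the preimage of $Y_0$. It is proper and quasi-projective over $B$, hence projective over $B$. The zero set of $g$ in $U$ lies in $\overline D$.

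Put $V=U\otimes_BR_n$, regarded as an $O_{K'}$-scheme through $U$, and let $D_V$ be the pull-back of $\overline D$. By Lemma \ref{regular}, the scheme $V$ is regular and $D_V$ is an snc divisor. The divisor $D_V$ contains the special fibre, so $V$ is flat over $O_{K'}$. By Lemma \ref{neighbourhood} (ii), the projection $V\to U$ is an isomorphism modulo $\varpi$. Conditions (a) and (b) concern closed subschemes of the special fibre, so they pass from $U$ to $V$. Thus $(V,D_V)$ is a semi-stable pair.

Let $W$ be a connected component of $V$ which meets the generic fibre over $\Spec R_n$. As $V$ is regular, $W$ is integral, and it is the closure of a point of that fibre. Corollary \ref{transfer} gives an alteration $W\to Y$ such that the preimage of $Z$ lies in the zero set of $g$, hence in $D=D_V\cap W$.
\end{proof}

\subsection{Alterations of degree prime to $\ell$}

An integral excellent scheme $S$ is {\it universally $\ell'$-resolvable} if the following holds. For every alteration $Y\to S$ and every closed subset $Z\subsetneq Y$, there is a projective alteration $W\to Y$ of degree prime to $\ell$ such that $W$ is regular and the preimage of $Z$ is an snc divisor. The next theorem replaces the fibration in curves.

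\begin{Theorem}\label{IT}
{\rm (Illusie--Temkin \cite[Exp.~X, Theorem 3.5]{ILO})} Let $S$ be noetherian and universally $\ell'$-resolvable, with $\ell$ invertible on $S$. Then every integral separated $S$-scheme of finite type which dominates $S$ is universally $\ell'$-resolvable.
\end{Theorem}

\begin{proof}[Proof of Theorem 2]
Write $\Lambda_n$ for $A_n$, respectively $R_n$. By Lemma \ref{Weierstrass} (ii), the scheme $Y$ is dominant and of finite type over some $\Lambda_m$. In view of Theorem \ref{IT} it is enough to show that $\Spec\Lambda_n$ is universally $\ell'$-resolvable. We use induction on $n$, for all $K$ at once. For $n=0$ one takes the normalization.

Let $n\geq1$, let $Y\to\Spec\Lambda_n$ be an alteration and let $Z\subsetneq Y$ be closed. By Chow's lemma and by blowing up $Z$, we may assume that $Y$ is projective and that $Z$ is the support of a Cartier divisor. Since $\ell\neq{\rm char}\,K$, Lemma \ref{inseparable} allows us to assume that $Y$ is generically \'etale over $\Lambda_n$. We apply Proposition \ref{algebraization} to $(Y,Z)$ if $\Lambda_n=R_n$, and to their closures in a projective space over $R_n$ if $\Lambda_n=A_n$.

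Put $Y_0'=Y_0$, respectively $Y_0'=Y_0[1/\varpi]$. This scheme is dominant and of finite type over $\Lambda_{n-1}$. By induction and Theorem \ref{IT} there is a projective alteration $U\to Y_0'$ of degree $e$ prime to $\ell$, such that $U$ is regular and the zero set of $g$ in $U$ is an snc divisor. By Lemma \ref{regular} these two properties also hold for $V=U\otimes_BR_n$.

In particular, the $\kappa(Y)$-algebra of dimension $e$ in Corollary \ref{transfer} is a product of fields. One of them has degree prime to $\ell$. The corresponding connected component $W$ of $V$ is a regular projective alteration of $Y$ of that degree. The preimage of $Z$ in $W$ is the support of a Cartier divisor and lies in an snc divisor. So it is an snc divisor itself.
\end{proof}

\subsection{Nodal towers}

Now let $K$ be algebraically closed. We define recursively what it means for an admissible formal $O$-scheme $\fW$, together with an analytic subset $\partial\fW\subset\fW^{rig}$ called its boundary, to be a {\it nodal tower}. The nodal tower of height $0$ is $\Spf O$ with empty boundary. A nodal tower $\fW$ of height $\delta$ is an open formal subscheme of a split semi-stable formal curve over a nodal tower $\fW_1$ of height $\delta-1$, whose generic fibre is smooth over $\fW_1^{rig}\setminus\partial\fW_1$. Its boundary is the trace on $\fW^{rig}$ of the union of the preimage of $\partial\fW_1$ and of finitely many disjoint sections into the smooth locus.

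An open formal subscheme of a nodal tower of positive height is again a nodal tower. By induction on the height, the special fibre of $\fW$ is reduced and $\partial\fW$ is nowhere dense. Moreover $\fW^{rig}$ is normal. Indeed, by Serre's criterion, a flat family of nodal curves over a normal base is normal if it is smooth over a Zariski dense open subset.

\begin{Proposition}\label{tower}
Let $Y$ be of type $(m,d)$ and let $Z\subsetneq Y$ be closed. Then there is an alteration $W\to Y$, with $W$ projective over $R_m$, such that $\widehat W$ is a nodal tower of height $m+d$ whose boundary contains all points of $\widehat W^{rig}$ lying over $Z$.
\end{Proposition}

\begin{proof}
We use induction on $2m+d$. If $m=d=0$, then $Y=\Spec O$. If $d\geq1$, choose $X_1\to S_1$ and $D_1$ as in Lemma \ref{fibration}, and let $S_2\to S_1$ be the alteration given by the induction hypothesis for $(S_1,D_1)$. Then $W=X_1\times_{S_1}S_2$ has the required properties.

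Let $d=0$ and $m=n\geq1$. Again we may assume that $Y$ is generically \'etale over $R_n$, and we choose $g,B,Y_0$ as in Proposition \ref{algebraization}. Let $\overline U\to\overline Y_0$ be given by the induction hypothesis for $(\overline Y_0,Z_0)$. Let $U$ be the preimage of $Y_0$ and put $V=U\otimes_BR_n$. By Lemma \ref{neighbourhood} (ii) we have $\widehat V=\widehat U$. This is a nodal tower, and its boundary contains the zeros of $g$.

The analytification of $V[1/\varpi]$ is $\widehat V^{rig}$, so $V[1/\varpi]$ is normal. Choose a connected component $V_1$ of it which meets the generic fibre over $\Spec R_n$, and let $W$ be its reduced closure in $V$. By Corollary \ref{transfer}, $W$ is an alteration of $Y$, and $g$ vanishes on the preimage of $Z$.

It remains to see that $\widehat W$ is open in $\widehat V$. The special fibre of $\widehat V$ is reduced, so every power-bounded function on $\widehat V^{rig}$ extends to $\widehat V$ \cite[Proposition 1.1]{BLR}. The idempotent which defines $V_1$ therefore cuts out an open and closed formal subscheme $\fW\subset\widehat V$. Both $\fW$ and $\widehat W$ are $O$-flat closed formal subschemes of $\widehat V$, and they have the same generic fibre. Hence they are equal.
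\end{proof}

\section{Alterations of rigid analytic varieties}

\subsection{Completion of a semi-stable pair}

\begin{Lemma}\label{localform}
Let $K$ be discretely valued, and let $(W,D)$ be a semi-stable pair over $O$. Let $H$ be a union of components of $D$ none of which lies in $W_k$. Then $(\widehat W,\widehat H)$ is a strictly semi-stable formal pair.
\end{Lemma}

\begin{proof}
Let $w\in W_k$ be a closed point. Choose local equations $t_1,\ldots,t_a$ of the components of $W_k$ through $w$ and $s_1,\ldots,s_b$ of the other components of $D$ through $w$. By (a) we can arrange that $t_1\cdots t_a$ is the uniformizer $\pi$. The subscheme $\Sigma$ defined by all $t_i$ and $s_i$ is smooth over $k$ by (b). Choose functions $z_1,\ldots,z_c$ near $w$ which restrict to \'etale coordinates on $\Sigma$. Near $w$ we get a morphism
$$W\to\Spec O[t,s,z]/(t_1\cdots t_a-\pi).$$
The functions $t_i,s_i$ form a regular sequence on both sides, and modulo this sequence the morphism is \'etale. By the local criterion it is flat at $w$. Its reduction modulo $\pi$ is of finite type, flat and unramified at $w$, hence \'etale near $w$. Both sides are flat over $O$, so the morphism of completions is \'etale near $w$. The subscheme $\widehat H$ is defined by the product of some of the $s_i$, and we count the other $s_i$ among the $z_i$.
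\end{proof}

\subsection{Proof of Theorems 1 and 3}

Embed $X$ as a closed subspace in $\bP^r_K\times\Sp A_N$. By relative GAGA \cite{Ko}, $X$ and $Z$ are the analytifications of closed subschemes $X^{alg}$ and $Z^{alg}$ of $\bP^r_{A_N}$, and $X^{alg}$ is integral. Let $Y_1$ be the closure of $X^{alg}$ in $\bP^r_{R_N}$. Then $\widehat Y_1$ is a formal model of $X$.

By Raynaud's theorem \cite[Theorem 4.1]{BL}, the admissible blow-up of $\widehat Y_1$ in some coherent open ideal dominates $\fX$. This ideal contains a power of $\varpi$, so it comes from an ideal $J\subset\cO_{Y_1}$ of finite type. Choose also an ideal $J_Z\subset\cO_{Y_1}$ of finite type which defines $Z^{alg}$ on the generic fibre. Let $Y$ be the blow-up of $Y_1$ in $J\cdot J_Z$, and let $Z_Y\subset Y$ be the support of the Cartier divisor defined by $J_Z$. Lemma \ref{Weierstrass} (ii), applied to the kernel of $R_N\to\cO(Y)$, makes $Y$ a scheme of type $(m,d)$ for some $m$ and $d$.

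Let $W\to Y$ be the alteration attached to $(Y,Z_Y)$ by Theorem \ref{semistable}, respectively by Proposition \ref{tower}. The ideal $J$ becomes invertible on $\widehat W$. Hence $\widehat W\to\widehat Y_1$ factors through the admissible blow-up, and we get a morphism
$$\fX':=\widehat W\longrightarrow\fX .$$
Its generic fibre $\varphi$ is the analytification of the projective alteration $W[1/\varpi]\to X^{alg}$. So $\varphi$ is a projective alteration. If $K$ is algebraically closed, this proves Theorem 3.

In the situation of Theorem 1, the preimage of $Z_Y$ in $W$ is the support of a Cartier divisor and lies in $D$. It is thus a union of components of $D$. Let $H$ be the union of those among them which do not lie in the special fibre, and put $\fD'=\widehat H$. Then $(\fD')^{rig}=\varphi^{-1}(Z)$, and $(\fX',\fD')$ is a strictly semi-stable formal pair over $O_{K'}$ by Lemma \ref{localform}. \qed

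\begin{Corollary}
Let $K$ and $X$ be as in Theorem 1, and let $X_1,\ldots,X_k\subset X$ be quasi-compact admissible open subsets. Then $\fX'$ can be chosen such that each $\varphi^{-1}(X_i)$ is the generic fibre of an open formal subscheme of $\fX'$. In particular, each $X_i$ has an alteration with a strictly semi-stable model.
\end{Corollary}

\begin{proof}
By \cite[Lemma 4.4]{BL} there is a model $\fX$ in which all $X_i$ are induced by open formal subschemes. Apply Theorem 1 to this model.
\end{proof}

\section{Examples}

\subsection{A pair which is not algebraizable}

The following construction goes back to Whitney \cite{Wh}. Let $\gamma\in K\langle z\rangle$ be transcendental over $K(z)$, and consider in $X=\Sp K\langle x,y,z\rangle$ the hypersurface
$$Z:\quad xy(x-y)(x-zy)(x-\gamma(z)y)=0 .$$
Near a general point of the $z$-axis, this axis is the singular locus of $Z$, and the transversal tangent cone consists of five lines. Both $z$ and $\gamma(z)$ occur as cross ratios of these lines. For an algebraic surface the cross ratios would be algebraic functions on the singular curve, hence algebraically dependent. So near such a point $Z$ is not an open subspace of an algebraic variety, and the theorems of \cite{dJ1} cannot be applied to $(X,Z)$ directly. Theorem 1 does apply to this pair.

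\subsection{Fields with $[K:K^p]=\infty$}

For this example we drop the standing assumption and let $[K:K^p]=\infty$. Choose a null sequence $a_0,a_1,\ldots$ of $p$-independent elements of $O$, and let
$$X=\Sp K\langle T,S\rangle\big/\Big(S^p-\sum\nolimits_ia_iT^{pi}\Big).$$
This is a reduced and irreducible affinoid curve. We claim that no alteration of $X$ is smooth over a finite extension of $K$. Suppose that there is one. After a further finite extension $K'$, it has a rational point over $T=0$, with completed local ring $K'[[w]]$. There $T(w)$ is non-zero and has no constant term. Taking $p$-th roots, we find
$$\sum\nolimits_ia_i^{1/p}\,T(w)^i=S(w)\in K'[[w]].$$
Comparing lowest order terms shows successively that all $a_i^{1/p}$ lie in $K'$. This contradicts $[K':K]<\infty$. So the assumption $[K:K^p]<\infty$ is necessary for Theorem 1.

\subsection{Proper spaces without divisors}

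Let ${\rm char}\,K=0$. Let $X$ be smooth, proper and geometrically simply connected, and suppose that no base change of $X$ to a finite extension of $K$ contains a divisor. Let $X'\to X$ be an alteration with $X'$ normal and connected. The finite part of its Stein factorization is \'etale by purity of the branch locus, so it is $X_{K'}\to X$ for a finite extension $K'$. Thus $X'$ is a modification of $X_{K'}$. For such $X$, the conclusion of Theorem 1 would therefore give a semi-stable model of a {\it modification}, as predicted by the semi-stable reduction conjecture. Our method uses ramified coverings in an essential way and gives no information in this case.

\begin{thebibliography}{BGR}

\bibitem[Be]{Be} V.~Berkovich, {\it Smooth $p$-adic analytic spaces are locally contractible}, Invent. Math. 137 (1999).

\bibitem[BGR]{BGR} S.~Bosch, U.~G\"untzer, R.~Remmert, {\it Non-Archimedean analysis}, Grundlehren 261, Springer, 1984.

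\bibitem[BL]{BL} S.~Bosch, W.~L\"utkebohmert, {\it Formal and rigid geometry I. Rigid spaces}, Math. Ann. 295 (1993).

\bibitem[BLR]{BLR} S.~Bosch, W.~L\"utkebohmert, M.~Raynaud, {\it Formal and rigid geometry IV. The reduced fibre theorem}, Invent. Math. 119 (1995).

\bibitem[CP]{CP} V.~Cossart, O.~Piltant, {\it Resolution of singularities of arithmetical threefolds}, J. Algebra 529 (2019).

\bibitem[dJ1]{dJ1} A.~J.~de Jong, {\it Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[dJ2]{dJ2} A.~J.~de Jong, {\it Families of curves and alterations}, Ann. Inst. Fourier 47 (1997).

\bibitem[El]{El} R.~Elkik, {\it Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. 6 (1973).

\bibitem[GR]{GR} O.~Gabber, L.~Ramero, {\it Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.

\bibitem[GZ]{GZ} O.~Gabber, B.~Zavyalov, {\it Algebraization techniques and rigid-analytic Artin--Grothendieck vanishing}, preprint.

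\bibitem[Ha]{Ha} U.~Hartl, {\it Semi-stable models for rigid-analytic spaces}, Manuscripta Math. 110 (2003).

\bibitem[ILO]{ILO} L.~Illusie, Y.~Laszlo, F.~Orgogozo (eds.), {\it Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque 363--364 (2014).

\bibitem[Ki]{Ki} R.~Kiehl, {\it Ausgezeichnete Ringe in der nichtarchimedischen analytischen Geometrie}, J. reine angew. Math. 234 (1969).

\bibitem[Ko]{Ko} U.~K\"opf, {\it \"Uber eigentliche Familien algebraischer Variet\"aten \"uber affinoiden R\"aumen}, Schriftenreihe Math. Inst. Univ. M\"unster, 2. Serie, Heft 7 (1974).

\bibitem[Te1]{Te1} M.~Temkin, {\it Desingularization of quasi-excellent schemes in characteristic zero}, Adv. Math. 219 (2008).

\bibitem[Te2]{Te2} M.~Temkin, {\it Altered local uniformization of Berkovich spaces}, Israel J. Math. 221 (2017).

\bibitem[Va]{Va} P.~Valabrega, {\it On the excellent property for power series rings over polynomial rings}, J. Math. Kyoto Univ. 15 (1975); {\it A few theorems on completion of excellent rings}, Nagoya Math. J. 61 (1976).

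\bibitem[Wh]{Wh} H.~Whitney, {\it Local properties of analytic varieties}, in: Differential and Combinatorial Topology, Princeton Univ. Press, 1965.

\bibitem[Za]{Za} B.~Zavyalov, {\it Altered local uniformization of rigid-analytic spaces}, Israel J. Math. 262 (2024).

\end{thebibliography}

\end{document}
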